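\documentclass{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}[remark]{Example}

\def\E{\mathbb{E}}\def\prob{\mathbb{P}}\def\reals{\mathbb{R}}
\def\<{\langle}\def\>{\rangle}\def\eps{\varepsilon}\def\sT{{\sf T}}
\def\btheta{{\boldsymbol\theta}}\def\bpsi{{\boldsymbol\psi}}
\def\bX{{\boldsymbol X}}\def\bx{{\boldsymbol x}}\def\bz{{\boldsymbol z}}
\def\be{{\boldsymbol e}}\def\bv{{\boldsymbol v}}\def\bff{{\boldsymbol f}}
\def\bp{{\boldsymbol p}}\def\bq{{\boldsymbol q}}\def\bg{{\boldsymbol g}}
\def\sX{{\sf X}}\def\sM{{\sf M}}\def\Ls{{\sf L}}\def\normal{{\sf N}}
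\def\cL{\mathcal{L}}\def\cD{\mathcal{D}}\def\cN{\mathcal{N}}\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}\def\cE{\mathcal{E}}\def\cJ{\mathcal{J}}\def\cB{\mathcal{B}}
\def\cT{\mathcal{T}}\def\cW{\mathcal{W}}
\def\rH{{\rm H}}\def\rE{{\rm E}}\def\KL{{\rm KL}}\def\lmin{\lambda_{\min}}
\def\Trec{T_{\rm rec}}

\title{The learning threshold and the escape time of\\ gradient descent with random data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider randomly initialized gradient descent for a multi-index model with $n$ Gaussian samples in dimension $d$, where $n/d\to\delta$. Dynamical mean field theory (DMFT) describes any bounded number of steps. However, `hard' directions of the signal, such as the one in phase retrieval, are not learned in a bounded number of steps. Montanari and Wang conjectured that their recovery on logarithmic time scales is governed by a negative outlier of the Hessian along the DMFT trajectory.

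We prove this prediction provided that the uninformative part of the Hessian has no competing instability. If the informative outlier converges to $\zeta_*<0$ and lies below that part, then weak recovery first occurs after $(1+o(1))\log d/(2\log(1+\eta|\zeta_*|))$ steps of size $\eta$. If neither part is unstable, recovery does not occur in $O(\log d)$ steps, and if both are strictly stable it never occurs. The DMFT trajectory is not required to converge, and $\zeta_*$ solves an explicit equation for any fixed network width. We verify the hypotheses for a class of non-convex models, obtaining an unconditional sharp threshold. The proof realizes DMFT as gradient descent in a Hilbert space. An entropy argument then shows that the finite-dimensional iterates are isometric to an approximate orbit of that deterministic dynamics.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

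Suppose that the responses $y_i$ depend on covariates $\bx_i\in\reals^d$, $i\le n$, through a low-dimensional projection $\btheta_*^{\sT}\bx_i$. We fit weights $\btheta\in\reals^{d\times k}$, for instance the first layer of a network with $k$ neurons, by gradient descent from a random initialization:
\begin{align}
\btheta^{t+1}=F_n(\btheta^t):=\btheta^t-\eta\nabla\cL_n(\btheta^t)\,,\qquad
\cL_n(\btheta):=\frac1n\sum_{i=1}^n\Ls(\btheta^{\sT}\bx_i;y_i)+\frac\lambda2\|\btheta\|^2\,.\label{eq:GD}
\end{align}
How large must $\delta=n/d$ be for this algorithm to find $\btheta_*$, and how long does it take?

Questions of this type are a main reason for the interest in dynamical mean field theory (DMFT). Celentano, Cheng and Montanari \cite{CCM21} proved that DMFT gives the exact limit of such dynamics when $n,d\to\infty$ with the time horizon fixed. This is not enough when the model has a symmetry. If $y_i$ is an even function of $\<\btheta_*,\bx_i\>$, the overlap with $\btheta_*$ starts at order $d^{-1/2}$, and the DMFT overlap is zero at all times and for every $\delta$. Learning needs at least of order $\log d$ steps, and is triggered by the finite-size fluctuations that DMFT discards.

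Physicists have proposed to locate the threshold by following DMFT to long times and asking whether the Hessian there has a negative eigenvalue whose eigenvector is correlated with the signal \cite{SBC20,BBC25}. Montanari and Wang \cite{MW26} established this spectral transition rigorously for two-layer networks at bounded times. They put forward the hypothesis that it determines the behavior of gradient descent on logarithmic time scales, and left the proof as an open problem.

\subsection{From bounded to logarithmic horizons}

There are three obstacles. First, an error bound of the form $e^{Ct}/\sqrt d$ becomes useless before learning starts, unless $C$ is the true rate of instability. Second, the DMFT trajectory is expected in important cases to be only marginally stable and to `age' rather than converge, so one cannot linearize around a fixed point. Third, to prove that learning takes place one needs a \emph{lower} bound on a fluctuation of order $d^{-1/2}$, which is no larger than the error of DMFT itself.

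Our results are stated in terms of two numbers computed from DMFT. The number $\mu$ is the long-time bottom of the Hessian spectrum on directions orthogonal to the hard part of the signal, in a small neighborhood of the trajectory. The number $\zeta_*\le\mu$ is the bottom of the spectrum on all directions. With $\tau_d:=\log d/(2\log(1-\eta\zeta_*))$, and assuming that one-time marginals of DMFT have a limit, we prove the following.
\begin{center}
\begin{tabular}{lll}
\hline
Regime & DMFT is accurate & First weak recovery\\
\hline
$\zeta_*>0$ & for all $t\ge0$ & never\\
$\zeta_*=0$ & for $t\le C\log d$, any $C$ & not in $O(\log d)$ steps\\
$\zeta_*<\min(0,\mu)$ & for $t\le(1-\eps)\tau_d$ & at step $(1+o(1))\tau_d$\\
$\zeta_*=\mu<0$ & for $t\le(1-\eps)\tau_d$ & not before step $(1-\eps)\tau_d$\\
\hline
\end{tabular}
\end{center}
In particular, whenever $\mu\ge0$ the spectral transition is the sharp threshold for learning in logarithmic time. In the last regime the fastest instability is present in uninformative directions, and we only obtain a lower bound on the learning time.

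\subsection{Technical contributions}

\begin{description}
\item[Threshold and escape time.] Theorems \ref{thm:escape} and \ref{thm:threshold} establish the table above for general multi-index models and smooth losses. The outlier equation holds for every fixed width, while \cite{MW26} treats width one and the large-width limit.
\item[Proof technique.] We write DMFT as gradient descent in a Hilbert space, with $\bX$ replaced by a bounded operator. Theorem \ref{thm:lift} shows that $T$ steps of \eqref{eq:GD} are isometric to an orbit of this system with an error of order $T^{3/2}/\sqrt d$ per step, up to logarithms. No stability or non-degeneracy assumption is needed.
\item[Fixed points.] The paper \cite{CCM21} asks when DMFT converges exponentially to one of its `replica symmetric' fixed points, and proves this under strong convexity. For gradient descent, Theorem \ref{thm:fixed} shows that $\mu>0$ suffices.
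\item[Unconditional results.] Corollary \ref{cor:sharp} gives a sharp threshold under an explicit inequality on the loss. Corollary \ref{cor:large} shows that $O(d)$ samples suffice for a large class of single-index models, including marginally stable ones.
\end{description}

Section \ref{sec:related} discusses earlier work. Sections \ref{sec:main} and \ref{sec:app} contain the general results and their applications. The main proofs are in Sections \ref{sec:lift} and \ref{sec:escape}, and the remaining ones in the appendices.

\section{Related work}\label{sec:related}

Rigorous DMFT for learning problems on bounded horizons is developed in \cite{CMW20,CCM21,GTM22,FW26,DGPZ26}, among others. Finite-sample bounds for first order methods appear in \cite{RV18,LW22,Ree25,CCPV25}. Sharp thresholds from a random start are known for approximate message passing (AMP), in $\mathbb{Z}_2$ synchronization \cite{LFW23} and in phase retrieval \cite{CSX26}. In those works the Onsager correction reduces the limit dynamics to a scalar recursion. Gradient descent has no such reduction.

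For gradient descent from a random start, \cite{CCFM19,Han25} obtain long-time guarantees when $n/d$ grows at least polylogarithmically. The authors of \cite{KJW26} prove that a large constant $n/d$ suffices for a truncated quadratic activation, using either a spherical flow or a small initialization. At fixed $n/d$, spectral initialization is studied in \cite{CS25}, and trivialization of the landscape in \cite{MS26}. None of these works locates the threshold for random initialization. The closest work is \cite{MW26}, from which we take the notion of hard directions and the mechanism that we prove. Outlier equations of the type \eqref{eq:outlier} originate in the analysis of spectral estimators \cite{LL20,MM19}.

Several tools are borrowed. Gaussian conditioning is due to \cite{Bol14,BM11}. Our operator $\sX$ is a Hilbert space form of the familiar splitting of a matrix product into a Gaussian term and an Onsager term, as organized in \cite{Yan20}; see \cite{CCM26} for a Hilbert space formulation of training in infinite residual networks. The entropy bound for one coordinate of a conditioned product measure is Csisz\'ar's argument \cite{Csi84}, and we combine it with the sequential coupling in Talagrand's proof of his transport inequality \cite{Tal96}. Comparing two nearby trajectories to prove escape from a saddle is an idea from \cite{JGN17}. The expression for the spectral edge in Proposition \ref{prop:meaning} is of the type found by Lehner \cite{Leh99}.

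\paragraph{Notational conventions.} Boldface is reserved for objects whose dimension grows with $d$. The space $\reals^d$ has its usual scalar product, while $\reals^n$ has $\<\bff,\bg\>=n^{-1}\sum_if_ig_i$. Thus the matrix $\bX$ with rows $\bx_i^\sT$ has adjoint $\bX^*=\bX^\sT/n$, and $\|\bX\|\to1+\delta^{-1/2}$ in probability. Operators act on $k$-tuples of vectors componentwise, and $k\times k$ matrices act on $k$-tuples as on column vectors. The norm $\|\cdot\|$ is the Hilbert norm of a vector, tuple or random variable, and the operator norm of an operator. We write $|\cdot|$ for norms in fixed dimension and $\lmin$ for the infimum of the spectrum. Constants $C,c$ do not depend on $d$ or $t$. `With high probability' means with probability tending to one as $d\to\infty$.

\section{Main results}\label{sec:main}

\subsection{Setting}

Let $\btheta_*\in\reals^{d\times k_*}$ have orthonormal columns, and let $y_i=\varphi(\btheta_*^\sT\bx_i,z_i)$. The parameters $k,k_*,\delta,\eta,\lambda$ and the functions $\Ls,\varphi$ are fixed. For $\xi=(w,z)$ put $\ell(r;\xi):=\nabla_r\Ls(r;\varphi(\xi))$. Let $\cD$ be the closed convex hull of the range of $\nabla_r\ell$, and $M$ the largest operator norm of a matrix in $\cD$.

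\begin{assumption}\label{ass}
\begin{itemize}
\item[(a)] We have $n=\lfloor\delta d\rfloor$. The variables $\bx_i\sim\normal(0,I_d)$, $z_i\sim\normal(0,1)$ and the entries $\theta^0_{ja}\sim\normal(0,1/d)$ of $\btheta^0$ are independent.
\item[(b)] We have $\Ls\ge0$, $\lambda\ge0$ and $\E\,\Ls(0;y_1)<\infty$. Both $f=\ell$ and $f=\nabla_r\ell$ satisfy
\[|f(r;\xi)-f(r';\xi')|\le C|r-r'|+C(1+|\xi|+|\xi'|)^C|\xi-\xi'|\,.\]
\item[(c)] The step size satisfies $\eta M_0<1$, where $M_0:=M(1+\delta^{-1/2})^2+\lambda$.
\end{itemize}
\end{assumption}

This assumption is in force throughout. It covers two-layer networks with fixed second layer and square loss, when the activation and its first three derivatives are bounded and $\varphi$ is bounded and Lipschitz. It also covers phase retrieval, $y=w^2$, with GeLU neurons and a smoothed Huber loss. The results also hold if the columns of $\btheta^0$ are uniform on the sphere (Remark \ref{rmk:sphere}).

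Let $\xi=(w^*,z)\sim\normal(0,I_{k_*+1})$ and $y=\varphi(\xi)$. As in \cite{MW26}, we split $\btheta_*=(\btheta_\rE,\btheta_\rH)$ and $w^*=(w_\rE,w_\rH)$, where $w_\rH\in\reals^h$, $h\ge1$, satisfies
\begin{align}
\E[w_\rH\mid y,w_\rE]=0\,.\label{eq:hard}
\end{align}
The columns of $\btheta_\rH$ are the \emph{hard directions}. For an even link function one can take $\btheta_\rH=\btheta_*$. The time of weak recovery at level $c$ is
\[\Trec(c):=\inf\{t\ge0:\ \|\btheta_\rH^\sT\btheta^t\|_F\ge c\}\,.\]

\subsection{Dynamical mean field theory}

Let $K=\bigoplus_{j\ge0}K_j$ be an orthogonal sum of separable infinite-dimensional real Hilbert spaces. Let $\Omega$ be a probability space generated by a standard Gaussian $z$ and an independent isonormal process $A:K\to L^2(\Omega)$. That is, $A$ is a linear isometry onto a space of centered Gaussian variables. Put $\cF_j:=\sigma(z,AK_0,\dots,AK_j)$. Fix a linear isometry $B:L^2(\Omega)\to K$ which maps $L^2(\cF_j)$ onto $K_1\oplus\dots\oplus K_{j+1}$ for every $j$. The limit of the data matrix is the operator
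\begin{align}
\sX:=A+\delta^{-1/2}B^*:\ K\to L^2(\Omega)\,,\qquad\|\sX\|\le1+\delta^{-1/2}\,.
\end{align}
Let $(e_j)_{j\ge1}$ be an orthonormal basis of $K_0$. Let $\theta_*=(\theta_\rE,\theta_\rH)$ consist of its first $k_*$ elements and $\theta^0\in K^k$ of the next $k$. Set $w^*=A\theta_*$, $\xi=(w^*,z)$ and $y=\varphi(\xi)$.

\begin{definition}
The \emph{DMFT trajectory} is gradient descent on $\cL(\theta):=\E\,\Ls(\sX\theta;y)+\lambda\|\theta\|^2/2$ over $K^k$:
\begin{align}
\theta^{t+1}=F(\theta^t):=\theta^t-\eta\big(\sX^*\ell(\sX\theta^t;\xi)+\lambda\theta^t\big)\,.\label{eq:DMFT}
\end{align}
We write $r^t=\sX\theta^t$, $\ell^t=\ell(r^t;\xi)$, $D(\theta)=\nabla_r\ell(\sX\theta;\xi)$ and $D_t=D(\theta^t)$.
\end{definition}

Lemma \ref{lem:response} shows that \eqref{eq:DMFT} is the usual discrete-time DMFT, with its correlation and response functions. Since $\cL\ge0$ has an $M_0$-Lipschitz gradient, the standard descent inequality gives
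\begin{align}
\sum_{t\ge0}\|\theta^{t+1}-\theta^t\|^2\le2\eta\,\cL(\theta^0)<\infty\,.\label{eq:descent}
\end{align}

For a $\cD$-valued random matrix $D$ on $\Omega$, define the operator $H[D]v:=\sX^*(D\sX v)+\lambda v$ on $K^k$. The Hessian at time $t$ is $H_t:=H[D_t]$. By Assumption \ref{ass}(c), $I-\eta H[D]$ is positive and invertible. Let $\Theta_\rH\subset K$ be the span of $\theta_\rH$, let $\Pi$ be the orthogonal projection onto $\Theta_\rH^k$, and let $H^\perp[D]$ be the compression of $H[D]$ to $\ker\Pi$. With $\cN_t(\rho)$ the set of $\cD$-valued $D$ such that $\|D-D_t\|_{L^2}\le\rho$, we define
\begin{align}
\mu:=\lim_{\rho\downarrow0}\ \liminf_{t\to\infty}\ \inf_{D\in\cN_t(\rho)}\lmin(H^\perp[D])\,,\qquad
\zeta_*:=\min\Big\{\mu,\ \liminf_{t\to\infty}\lmin(H_t)\Big\}\,.
\end{align}

\subsection{Statement of main results}

Fix a Lipschitz test function $\phi:\reals^{k+k_*+1}\to\reals$, and write $\widehat\phi_t:=n^{-1}\sum_i\phi((\btheta^t)^\sT\bx_i,\btheta_*^\sT\bx_i,z_i)$.

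\begin{theorem}\label{thm:lift}
There is a constant $C$ such that the following holds for $1\le T\le d^{1/4}$ and $\eps_T:=T^{3/2}(\log d)^C/\sqrt d$. With high probability there is a linear isometry $J$ from the span of the columns of $\btheta_*,\btheta^0,\dots,\btheta^{T+1}$ into $K$ such that $J\btheta_*=\theta_*$ and, for all $t\le T$,
\[
\|J\btheta^0-\theta^0\|\le\eps_T\,,\qquad\|J\btheta^{t+1}-F(J\btheta^t)\|\le\eps_T\,,\qquad|\widehat\phi_t-\E\phi(\sX J\btheta^t,\xi)|\le\eps_T\,.
\]
\end{theorem}

For $s,t\in\mathbb{N}\cup\{*\}$, let $C_\theta(s,t)$ be the matrix of scalar products between the components of $\theta^s$ and $\theta^t$, where the index $*$ refers to the signal. Let $\widehat C_\theta(s,t)$ be its counterpart in $\reals^d$. We measure the error of DMFT by
\[
{\rm Err}(T):=\sup_{s,t\in[0,T]\cup\{*\}}|\widehat C_\theta(s,t)-C_\theta(s,t)|+\sup_{t\le T}|\widehat\phi_t-\E\phi(r^t,\xi)|\,,
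\]
and for $\zeta<0$ we set
\[\tau_d(\zeta):=\frac{\log d}{2\log(1-\eta\zeta)}\,.\]
The next theorem makes no convergence assumption on DMFT.

\begin{theorem}\label{thm:escape}
\begin{itemize}
\item[(a)] Fix $\eps\in(0,1)$ and $C>0$. Let $T=(1-\eps)\tau_d(\zeta_*)$ if $\zeta_*<0$, let $T=C\log d$ if $\zeta_*=0$, and let $T=\infty$ if $\zeta_*>0$. Then ${\rm Err}(T)\to0$ and $\sup_{t\le T}\|\btheta_\rH^\sT\btheta^t\|_F\to0$ in probability.
\item[(b)] Let $\zeta_1<\zeta_2<\min(0,\mu)$. Suppose that $\Sigma_t:={\rm spec}(H_t)\cap(-\infty,\zeta_2)$ is non-empty for all large $t$, and that $\limsup_{t}\sup\Sigma_t\le\zeta_1$. Then there is $c_0>0$ such that, for every $\eps>0$, with high probability
\[\Trec(c_0)\le(1+\eps)\,\tau_d(\zeta_1)\,.\]
\end{itemize}
\end{theorem}

The two bounds match when one-time marginals converge. For a random symmetric matrix $D$, consider the equation
\begin{align}
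\delta^{-1}Q=(\lambda-\zeta)I_k+\E\,\Phi(D,Q)\,,\qquad\Phi(D,Q):=D-D(D+Q)^{-1}D\,.\label{eq:MDE}
\end{align}
By a solution we mean a symmetric $k\times k$ matrix $Q$ satisfying \eqref{eq:MDE} with $D+Q\succeq cI_k$ almost surely, for some $c>0$. If there is a largest solution $Q(\zeta)$, define the $hk\times hk$ matrix
\begin{align}
\sM(\zeta):=\E\big[w_\rH w_\rH^\sT\otimes\Phi(D,Q(\zeta))\big]+(\lambda-\zeta)I_{hk}\,.\label{eq:outlier}
\end{align}

\begin{theorem}\label{thm:threshold}
Suppose that $(D_t,w_\rH)$ converges in law to some $(D,w_\rH)$ as $t\to\infty$. Then $Q(\zeta)$ exists for all $\zeta<\mu$, and $\sM$ is continuous and strictly decreasing on $(-\infty,\mu)$. The number $\zeta_*$ is the smallest root of $\det\sM(\zeta)=0$ in $(-\infty,\mu)$, and equals $\mu$ if there is no root. Moreover:
\begin{itemize}
\item[(a)] If $\zeta_*<\min(0,\mu)$, then for all small enough $c>0$,
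\[\frac{\Trec(c)}{\log d}\longrightarrow\frac1{2\log(1+\eta|\zeta_*|)}\qquad\text{in probability.}\]
\item[(b)] If $\zeta_*\ge0$, then $\Trec(c)/\log d\to\infty$ in probability for every $c>0$. If $\zeta_*>0$, then $\Trec(c)=\infty$ with high probability.
\end{itemize}
Hence, if $\mu\ge0$, weak recovery takes place in $O(\log d)$ steps if and only if $\det\sM$ has a negative root.
\end{theorem}

\subsection{Interpretation of the spectral quantities}

The first part of the next proposition identifies $\zeta_*$ with the eigenvalue studied in \cite{MW26}. The second describes $\mu$ when the trajectory converges. The proof is in Appendix \ref{app:meaning}.

\begin{proposition}\label{prop:meaning}
\begin{itemize}
\item[(a)] In the setting of Theorem \ref{thm:threshold}, suppose $\zeta_*<\mu$. For every $\eps>0$ and every large enough fixed $t$, with high probability $|\lmin(\nabla^2\cL_n(\btheta^t))-\zeta_*|\le\eps$.
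\item[(b)] Suppose $\theta^t\to\theta^\infty$ in $K^k$, and put $D_\infty=D(\theta^\infty)$. Let ${\sf e}$ be the supremum of $\lambda+\lmin(\E\Phi(D_\infty,Q)-Q/\delta)$ over all $Q\succ0$ such that $Q+D\succ0$ for every $D\in\cD$. Then
\[\min\{{\sf e},\lmin(H^\perp[D_\infty])\}\le\mu\le\lmin(H^\perp[D_\infty])\,.\]
\end{itemize}
\end{proposition}

The number ${\sf e}$ is the variational expression for the left edge of the bulk spectrum, with the constraint imposed on the whole range of the Hessian of the loss. Thus, for a convergent trajectory, $\zeta_*<\mu$ holds as soon as the informative outlier lies below this edge and below all uninformative outliers.

\begin{remark}
We do not determine the sign of $\mu$ in general, and \cite{MW26} also leaves room for uninformative outliers. We do not expect that the comparison with $\mu$ can be dropped. An uninformative direction that grows faster may carry the iterates to a region with a different Hessian before the signal is amplified.
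\end{remark}

\section{Applications}\label{sec:app}

The results of this section are proved in Appendix \ref{app:applications}.

\subsection{Exponentially attractive fixed points}

\begin{theorem}\label{thm:fixed}
If $\mu>0$, then $\|\theta^t-\theta^\infty\|\le Ce^{-ct}$ for some $\theta^\infty\in K^k$. Let $r^\infty=\sX\theta^\infty$, $\ell^\infty=\ell(r^\infty;\xi)$, $D=D(\theta^\infty)$ and $S=Q(0)^{-1}$. There is a matrix $m\in\reals^{k\times(k_*-h)}$ such that
\begin{gather*}
r^\infty=\arg\min_r\Big\{\Ls(r;y)+\tfrac12\<r-w^\infty,S^{-1}(r-w^\infty)\>\Big\}\,,\qquad w^\infty=mw_\rE+g\,,\\
(\delta S)^{-1}=\lambda I_k+\E[D(I_k+SD)^{-1}]\,,\qquad\E[\ell^\infty w_\rE^\sT]+\lambda m=0\,,
\end{gather*}
where $g\sim\normal(0,\delta S\,\E[\ell^\infty\ell^{\infty\sT}]S)$ is independent of $\xi$, and the minimization is strongly convex.
\end{theorem}

These equations have the form of the fixed point equations in \cite[Section 4]{CCM21}, but no convexity of $\Ls$ is assumed.

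\subsection{A sharp threshold for regularized networks}

\begin{corollary}\label{cor:sharp}
Assume $\btheta_\rH=\btheta_*$, and put $d_-(y):=\inf_r\lmin(\nabla_r^2\Ls(r;y))$. Suppose that, for some $q>0$ with $qI_k+D\succ0$ for all $D\in\cD$,
\begin{align}
\lambda+\E\Big[\frac{q\,d_-(y)}{q+d_-(y)}\Big]-\frac q\delta>0\,.\label{eq:benign}
\end{align}
Then $\mu$ is at least the left-hand side, so Theorem \ref{thm:fixed} applies. Let
\[\sM(0)=\lambda I+\E\big[w^*w^{*\sT}\otimes D(I_k+SD)^{-1}\big]\,.\]
If $\lmin(\sM(0))>0$, then $\sup_{t\ge0}\|\btheta_*^\sT\btheta^t\|_F\to0$ in probability. If $\lmin(\sM(0))<0$, then $\Trec(c)/\tau_d(\zeta_*)\to1$ in probability for all small $c>0$.
\end{corollary}

\begin{example}\label{ex:both}
Both phases occur under \eqref{eq:benign}. Take $k=k_*=1$ and suppose that
\[\lambda_0:=-\E[(w^*)^2\Ls''(0;y)]>\max\{0,-\E d_-(y)\}\,,\qquad\eta(M+\lambda_0)<1\,.\]
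With $q=\sqrt\delta$, condition \eqref{eq:benign} holds for all $\lambda$ in a neighborhood of $\lambda_0$ and all large $\delta$. Moreover $\sM(0)\to\lambda-\lambda_0$ as $\delta\to\infty$. The first inequality above holds for $\Ls=(\sigma(r)-y)^2/2$ and $y=a\varphi_0(w^*)$ with $a$ large. Here $\sigma$ is any function which is bounded together with three derivatives and such that $\sigma''$ has a positive global maximum at $0$, and $\varphi_0\ge0$ is even, bounded and Lipschitz with $\E[((w^*)^2-1)\varphi_0(w^*)]>0$.
\end{example}

\subsection{Single-index models with linearly many samples}

The next result needs no regularization, and no convergence of DMFT.

\begin{corollary}\label{cor:large}
Let $k=k_*=h=1$ and $\eta(M+\lambda)<1$. Put $V(s):=\E\,\Ls(sG;y)+\lambda s^2/2$, with $G\sim\normal(0,1)$ independent of $\xi$. Suppose that the recursion $s_{t+1}=s_t-\eta V'(s_t)$, $s_0=1$, converges to a point $s_\infty$ with
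\[V''(s_\infty)>0\,,\qquad\zeta_\infty:=\lambda+\E[(w^*)^2\Ls''(s_\infty G;y)]<0\,.\]
Then, for every $\eps>0$, $\delta\ge\delta_0(\eps)$ and small $c>0$, we have $|\Trec(c)/\tau_d(\zeta_\infty)-1|\le\eps$ with high probability.
\end{corollary}

For instance, let $\sigma(r)=1-e^{-r^2/2}$, $y=\sigma(w^*)$, $\Ls=(\sigma(r)-y)^2/2$ and $\lambda=0$. Then $V(s)=\frac12(1+2s^2)^{-1/2}-(2+2s^2)^{-1/2}+{\rm const}$. The hypotheses hold with $s_\infty^2=(2^{1/3}-1)/(2-2^{1/3})$ and $\zeta_\infty=-(2+2s_\infty^2)^{-3/2}$.

\section{Proof of Theorem \ref{thm:lift}}\label{sec:lift}

\subsection{Proof outline}

We will prove a statement about arbitrary adaptive sequences of matrix--vector products. Fix deterministic orthonormal \emph{inputs} $\be_1,\dots,\be_m\in\reals^d$. A \emph{run} of length $T\ge m$ is a sequence $\bv_t\in\reals^d$, $\bff_t\in\reals^n$, $1\le t\le T$, with two properties.
\begin{itemize}
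\item The vector $\bv_t$ lies in the span of the inputs and of $(\bX^*\bff_s)_{s<t}$. It is a measurable function of $\bz$ and $(\bX\bv_s,\bX^*\bff_s)_{s<t}$.
\item We have $\bff_t=\phi_t(\bz,\bX\bv_1,\dots,\bX\bv_t)$ for a deterministic measurable function $\phi_t$ applied row-wise.
\end{itemize}

\begin{lemma}\label{lem:lift}
Let $T\le\sqrt n$ and $\eps:=CT\sqrt{\log n/n}$, with $C=C(\delta)$ and $n$ large. Outside an event of probability $C/n$, the following holds whenever $\|\bv_t\|,\|\bff_t\|\le n^3$ for all $t$. There are a linear isometry $J$ from ${\rm span}(\be_j,\bX^*\bff_t:j\le m,t\le T)$ into $K$ with $J\be_j=e_j$, and variables $z',r_1',\dots,r_T'\in L^2(\Omega)$, such that, with $f_t':=\phi_t(z',r_1',\dots,r_t')$ and for all $c\in\reals^T$,
\begin{gather}
\|z'-z\|\le\eps\,,\qquad\Big|\E f'_t-\frac1n\sum_{i}f_{t,i}\Big|\le n^{-3}\,,\label{eq:L0}\\
\Big\|\sum_tc_t(r_t'-\sX J\bv_t)\Big\|\le\eps\Big\|\sum_tc_t\bv_t\Big\|+n^{-3}|c|_1\,,\label{eq:L1}\\
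\Big\|\sum_tc_t(J\bX^*\bff_t-\sX^*f_t')\Big\|\le\eps\Big\|\sum_tc_tf'_t\Big\|+n^{-3}|c|_1\,.\label{eq:L2}
\end{gather}
\end{lemma}

The argument has four parts.
\begin{enumerate}
\item[I.] Express the run through orthonormal bases and independent Gaussian vectors.
\item[II.] Condition on the approximate values of all the coefficients. This has entropy cost $O(T^2\log n)$, which is shared among $n$ rows.
\item[III.] Realize a random row of the conditioned run on $\Omega$.
\item[IV.] Specialize to gradient descent.
\end{enumerate}

\subsection{Part I: Gaussian innovations}

Put $\bg_0=\bz$, and $\bq_j=\be_j$, $\bg_j=\bX\bq_j$ for $1\le j\le m$. In round $t=1,\dots,T$ we proceed as follows. Inductively $\bv_t\in{\rm span}(\bq_j:j<m+t)$, so $\bX\bv_t$ and $\bff_t$ are known. Choose measurably a unit vector $\bp_t\in\reals^n$, orthogonal to the earlier ones, such that $\bff_t\in{\rm span}(\bp_1,\dots,\bp_t)$. Reveal $\bX^*\bp_t$. Write its component orthogonal to $(\bq_j)_{j<m+t}$ as $\beta_t\bq_{m+t}$, with $\beta_t>0$ and $\|\bq_{m+t}\|=1$. Then reveal $\bX\bq_{m+t}$.

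At each stage, conditionally on the past, the compression of $\bX$ to the orthogonal complements of the vectors queried so far is a standard Gaussian matrix. Hence $n\beta_t^2\sim\chi^2_{d-m-t+1}$. Also $\<\bp_s,\bX\bq_{m+t}\>=\beta_t{\bf1}_{s=t}$ for $s\le t$, and the rest of $\bX\bq_{m+t}$ is standard Gaussian on ${\rm span}(\bp_s:s\le t)^\perp$. Add to this rest the vector $\sum_{s\le t}\kappa_{st}\bp_s$, with fresh independent $\kappa_{st}\sim\normal(0,1/n)$. The result is a vector $\bg_{m+t}\sim\normal(0,I_n)$ independent of the past. We obtain
\begin{align}
\bX\bq_j=\bg_j+\sum_{s\le j-m}\big(\delta^{-1/2}{\bf1}_{j=m+s}+E_{sj}\big)\bp_s\,,\qquad
\bX^*\bp_t=\sum_{1\le j<m+t}\<\bp_t,\bg_j\>\bq_j+\beta_t\bq_{m+t}\,,\label{eq:innov}
\end{align}
where $E_{s,m+t}=(\beta_t-\delta^{-1/2}){\bf1}_{s=t}-\kappa_{st}$. By Gaussian and $\chi^2$ tail bounds, with probability at least $1-1/n$,
\begin{align}
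\|E\|_F^2+\sum_t(\beta_t-\delta^{-1/2})^2\le CT^2\frac{\log n}{n}\,,\qquad\max_j\|\bg_j\|\le2\,.\label{eq:good}
\end{align}

\subsection{Part II: Conditioning on the coefficients}

Consider the event that \eqref{eq:good} and the norm bounds of the lemma hold. On this event, record the $O(T^2)$ numbers
\[\<\bq_j,\bv_t\>\,,\quad\<\bp_s,\bff_t\>\,,\quad\<\bp_s,\bg_j\>\,,\quad E_{sj}\,,\quad n^{-1}\textstyle\sum_if_{t,i}\]
to precision $n^{-10}$. This partitions the event into at most $\exp(C_1T^2\log n)$ cells. Put $\cE_0:=(C_1+1)T^2\log n$. The cells of probability less than $e^{-\cE_0}$ have total probability at most $1/n$, and we discard them. Fix any other cell, and let $\mathbb{Q}$ be $\prob$ conditioned on it. Then $\KL(\mathbb{Q}\|\prob)\le\cE_0$.

Let $I$ be uniform on $\{1,\dots,n\}$ and independent of everything else. Consider under $\mathbb{Q}$ the list of $I$-th coordinates
\begin{align}
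\bg_0(I),\dots,\bg_m(I),\ \big(\bX\bv_1(I),\bp_1(I)\big),\ \bg_{m+1}(I),\ \dots,\ \big(\bX\bv_T(I),\bp_T(I)\big),\ \bg_{m+T}(I)\,.\label{eq:list}
\end{align}
Let $Y_j$ be the part of the list preceding $\bg_j(I)$, and let $\mathcal{P}_j$ be the $\sigma$-field of everything revealed before $\bg_j$. With conditional laws and expectations taken under $\mathbb{Q}$,
\begin{align}
\cE_0&\ge\sum_j\E\,\KL\big({\rm Law}(\bg_j|\mathcal{P}_j)\,\|\,\normal(0,I_n)\big)
\ge\sum_j\sum_{i=1}^n\E\,\KL\big({\rm Law}(\bg_j(i)|\mathcal{P}_j)\,\|\,\normal(0,1)\big)\nonumber\\
&\ge n\sum_j\E\,\KL\big({\rm Law}(\bg_j(I)|Y_j)\,\|\,\normal(0,1)\big)\,.\label{eq:KL}
\end{align}
The first inequality is the chain rule. The second is superadditivity of relative entropy with respect to a product measure. The third is convexity, since $Y_j$ is a function of $\mathcal{P}_j$ and $I$.

\subsection{Part III: Realization in the limit space}

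We construct on $\Omega$, entry by entry, a copy $g_0',\dots,g_m',(r_1',p_1'),g_{m+1}',\dots$ of the list \eqref{eq:list}. Along the way we set
\[q_j':=e_j\ \ (j\le m)\,,\qquad q'_{m+t}:=Bp_t'\,,\qquad\gamma_0:=z\,,\qquad\gamma_j:=Aq_j'\,,\qquad U_t:=|Ae_{m+t}|\,.\]
The variable $g_j'$ is the increasing function of $\gamma_j$ that has the required conditional law given the preceding entries. The pair $(r_t',p_t')$ is sampled from its conditional law using $U_t$.

This is consistent. Indeed $\E[p_s'p_t']=\E_{\mathbb{Q}}\<\bp_s,\bp_t\>={\bf1}_{s=t}$. Since $B$ is an isometry into $K_0^\perp$, the vectors $q_j'$ are orthonormal and orthogonal to $(e_{m+t})_{t\ge1}$. So each new $\gamma_j$ or $U_t$ is independent of those used before. Talagrand's inequality $W_2^2(\nu,\normal(0,1))\le2\KL(\nu\|\normal(0,1))$ \cite{Tal96} and \eqref{eq:KL} give
\begin{align}
\sum_j\|g_j'-\gamma_j\|^2\le2\cE_0/n\,.\label{eq:W2}
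\end{align}

Now fix an outcome in the cell, and define $J\bq_j:=q_j'$ and $z':=g_0'$. Under $\mathbb{Q}$, each recorded number is within $n^{-10}$ of its value at this outcome. This proves \eqref{eq:L0}. It also shows that, with coefficients evaluated at this outcome and errors in $L^2(\Omega)$,
\[
r_t'=\sum_j\<\bq_j,\bv_t\>\Big(g_j'+\sum_s(\delta^{-1/2}{\bf1}_{j=m+s}+E_{sj})p_s'\Big)+O(n^{-5})\,,\qquad
f_t'=\sum_s\<\bp_s,\bff_t\>p_s'+O(n^{-5})\,.
\]
On the other hand, $\sX q_j'=\gamma_j+\delta^{-1/2}\sum_s{\bf1}_{j=m+s}p_s'$. The linear map $\bq_j\mapsto g_j'-\gamma_j+\sum_sE_{sj}p_s'$ has Hilbert--Schmidt norm at most $\eps$, by \eqref{eq:good} and \eqref{eq:W2}. This proves \eqref{eq:L1}.

Next, $p_t'$ is a function of $(\gamma_j)_{j<m+t}$ and $(U_s)_{s\le t}$. If $v\perp(q_j')_{j<m+t}$, then $Av$ has zero conditional mean given these variables, by sign symmetry. Therefore
\[\sX^*p_t'=\sum_{1\le j<m+t}\<p_t',\gamma_j\>q_j'+\delta^{-1/2}q_{m+t}'\,.\]
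Compare this with \eqref{eq:innov}. We have $\<\bp_t,\bg_j\>=\<p_t',g_j'\>+O(n^{-10})$, and Bessel's inequality gives $\sum_{t,j}\<p_t',g_j'-\gamma_j\>^2\le2\cE_0/n$. Hence the map $p_t'\mapsto J\bX^*\bp_t-\sX^*p_t'$ also has Hilbert--Schmidt norm at most $\eps$. This proves \eqref{eq:L2} and Lemma \ref{lem:lift}.

\subsection{Part IV: Application to gradient descent}

We take as inputs the Gram--Schmidt orthonormalization of the columns of $\btheta_*$, then of $\btheta^0$, then of a bounded number of further vectors. All of these are independent of $(\bX,\bz)$, and we condition on them. Then $J\btheta_*=\theta_*$ and, with high probability, $\|J\btheta^0-\theta^0\|\le\log d/\sqrt d$. One evaluation of $F_n$, or of a Hessian--vector product, takes $O(k)$ steps of a run.

\begin{lemma}\label{lem:transfer}
Let $T\le d^{1/4}$. Consider a run of length $O(T)$ which evaluates $F_n$ at points whose norms are at most $C\sqrt T$ with high probability. With high probability the following hold for all such points $\btheta,\tilde\btheta$.
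\begin{itemize}
\item[(a)] $\|JF_n(\btheta)-F(J\btheta)\|\le\eps_T$.
\item[(b)] Let $\Delta=J(\tilde\btheta-\btheta)$. There is a $\cD$-valued $D$ with $\|D-D(J\btheta)\|_{L^2}\le C\|\Delta\|+\eps_T$ and
\[\big\|J\big(F_n(\tilde\btheta)-F_n(\btheta)\big)-(I-\eta H[D])\Delta\big\|\le\eps_T\|\Delta\|+Cn^{-3}\,.\]
\item[(c)] If the run computes $\nabla^2\cL_n(\btheta)\bv$ for a unit vector $\bv$, then there is a $\cD$-valued $D$ with $\|D-D(J\btheta)\|_{L^2}\le\eps_T$ and $|\<\bv,\nabla^2\cL_n(\btheta)\bv\>-\<J\bv,H[D]J\bv\>|\le\eps_T$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\xi'$ consist of the variables that Lemma \ref{lem:lift} associates with $\bX\btheta_*$ and $\bz$. Then $\|\xi'-\xi\|\le C\eps$. Include the row-wise function $e^{|\xi|}$ in the run. By \eqref{eq:L0}, $\E e^{|\xi'|}\le C$ with high probability. Split according to whether $|\xi|+|\xi'|\le C\log n$, and use Assumption \ref{ass}(b). For $f\in\{\ell,\nabla_r\ell\}$ and any random $r$, this gives
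\[\|f(r;\xi')-f(r;\xi)\|_{L^2}\le(\log n)^C\eps\,.\]
Let $r'$ be associated with $\bX\btheta$. By \eqref{eq:L1}, $\|r'-\sX J\btheta\|\le C\eps\sqrt T$. Applying \eqref{eq:L2} to $f'=\ell(r';\xi')$ proves (a).

For (b), let $\tilde r'$ be associated with $\bX\tilde\btheta$. We have exactly $\ell(\tilde r';\xi')-\ell(r';\xi')=D(\tilde r'-r')$, with $D=\int_0^1\nabla_r\ell(r'+s(\tilde r'-r');\xi')\,{\rm d}s$. Apply \eqref{eq:L1} and \eqref{eq:L2} to these differences. For (c), apply them to $\bv$ and to the row-wise product of $\nabla_r\ell$ with $\bX\bv$, and take $D=\nabla_r\ell(r';\xi')$.
\end{proof}

With high probability $\cL_n(\btheta^0)\le C$ and $\eta(M\|\bX\|^2+\lambda)<1$. The descent inequality then gives $\|\btheta^t\|\le C\sqrt{t+1}$. Theorem \ref{thm:lift} follows from Lemma \ref{lem:transfer}(a) and \eqref{eq:L0}, after including the test function $\phi$ in the run.

\section{Proof of Theorems \ref{thm:escape} and \ref{thm:threshold}}\label{sec:escape}

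\subsection{Proof outline}

Put $u^t:=J\btheta^t-\theta^t$. By Theorem \ref{thm:lift} and the mean value formula,
\begin{align}
\|u^0\|\le\eps_T\,,\qquad\|u^{t+1}-(I-\eta H[\bar D_t])u^t\|\le\eps_T\,,\qquad\bar D_t\in\cN_t(C\|u^t\|)\,.\label{eq:dev}
\end{align}
In particular, $\max_{t\le t_0}\|u^t\|\le C(t_0)\eps_T$ for every fixed $t_0$. We proceed as follows.
\begin{enumerate}
\item[I.] Show that the spectrum of $H_t$ below $\mu$ is stable when $D_t$ is replaced by $\bar D_t$. This needs an argument, because $D\mapsto H[D]$ is not continuous from $L^2$ to operator norm.
\item[II.] Deduce the upper bound on $u^t$.
\item[III.] Show that if $u^t$ becomes macroscopic, then so does its overlap with the signal.
\item[IV.] Show that two suitably coupled trajectories cannot both stay near DMFT.
\item[V.] Pass to the limit $t\to\infty$ in the outlier equation.
\end{enumerate}

\subsection{Part I: Stability of the outliers}

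We identify $\Theta_\rH^k$ with $\reals^{hk}$. The next lemma is proved in Appendix \ref{app:schur}.

\begin{lemma}\label{lem:schur}
We have $\Pi\theta^t=0$ for all $t$. Moreover, there is a $\sigma$-field $\cG$ on $\Omega$, with respect to which all $r^t$ and $D_t$ are measurable, with the following property. Let $D$ be $\cG$-measurable and $\cD$-valued, and suppose $H^\perp[D]\succeq\zeta+\kappa$ with $\kappa>0$.
\begin{itemize}
\item[(a)] Equation \eqref{eq:MDE} has a largest solution $Q$. It satisfies $\kappa\delta\preceq Q\preceq C$ and $D+Q\succeq\kappa\delta$. If a sequence of such $D$, with the same $\zeta$ and $\kappa$, converges in law, then the matrices $Q$ converge to the largest solution for the limit law.
\item[(b)] There is a linear map $c\mapsto v(c)$ from $\Theta_\rH^k$ to $K^k$ such that
\[\Pi v(c)=c\,,\qquad(H[D]-\zeta)v(c)=\sM(\zeta)c\,,\qquad\|v(c)\|+\|\sX v(c)\|_{L^4}\le C\|c\|\,.\]
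\end{itemize}
The constant $C$ depends only on $\kappa,\delta,\lambda,M,k$ and a bound on $|\zeta|$.
\end{lemma}

Fix $\zeta<\mu$. There is $\kappa>0$ such that $H^\perp[D]\succeq\zeta+\kappa$ for all $D\in\cN_t(\rho)$, when $\rho$ is small and $t$ is large. Let $v_t(c)$ and $\sM_t(\zeta)$ be given by Lemma \ref{lem:schur} for $D_t$. Since $\cD$ is bounded, H\"older's inequality gives, for $D\in\cN_t(\rho)$,
\begin{align}
\|(H[D]-H_t)v_t(c)\|\le C\|D-D_t\|_{L^4}\|\sX v_t(c)\|_{L^4}\le C\sqrt\rho\,\|c\|\,.\label{eq:holder}
\end{align}
Every $v\in K^k$ can be written as $v=v_t(c)+v'$, with $c=\Pi v$ and $\Pi v'=0$. Then
\begin{align}
\<v,(H[D]-\zeta)v\>=\<c,\sM_t(\zeta)c\>+\<v',(H[D]-\zeta)v'\>+O(\sqrt\rho\,\|v\|^2)\,,\label{eq:form}
\end{align}
and the second term on the right is at least $\kappa\|v'\|^2$. For $D=D_t$ there is no error term. Hence
\begin{align}
\<c,\sM_t(\zeta)c\>=\min\{\<v,(H_t-\zeta)v\>:\ \Pi v=c\}\,,\label{eq:schurmin}
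\end{align}
and the spectrum of $H_t$ below $\zeta$ consists of as many eigenvalues as $\sM_t(\zeta)$ has negative eigenvalues. In particular there are at most $hk$ of them.

\begin{lemma}\label{lem:robust}
\begin{itemize}
\item[(a)] If $\zeta<\zeta_*$, then $H[D]\succeq\zeta$ for all $D\in\cN_t(\rho)$, when $\rho$ is small and $t$ is large.
\item[(b)] In the setting of Theorem \ref{thm:escape}(b), let $P_t$ be the spectral projection of $H_t$ onto $\Sigma_t$, and $P_t^\perp=I-P_t$. Then $\|P_{t+1}-P_t\|\to0$. There is $c_1\in(0,1]$ such that, for small $\rho$, large $t$ and $D\in\cN_t(\rho)$,
\[\|(H[D]-H_t)P_t\|\le C\sqrt\rho\,,\qquad P_t^\perp H[D]P_t^\perp\succeq(\zeta_2-C\sqrt\rho)P_t^\perp\,,\qquad\|\Pi P_tv\|\ge c_1\|P_tv\|\,.\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) By \eqref{eq:schurmin}, $\sM_t(\zeta)\succeq(\zeta_*-\zeta)/2$ for large $t$. Now use \eqref{eq:form}.

(b) Let $v$ be an eigenvector of $H_t$ with eigenvalue $\zeta\in\Sigma_t$. Since $H^\perp[D_t]-\zeta$ is invertible, $v=v_t(\Pi v)$ at this value of $\zeta$. The first bound follows from \eqref{eq:holder}, because $p:={\rm rank}\,P_t\le hk$.

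By \eqref{eq:form} at $\zeta_2$, the quadratic form of $H[D]$ is at least $\zeta_2-C\sqrt\rho$ on a subspace of codimension $p$. By the first bound, $H[D]$ is within $C\sqrt\rho$ of $P_tH_tP_t+P_t^\perp H[D]P_t^\perp$. The first block already has $p$ eigenvalues below $(\zeta_1+\zeta_2)/2$. The min--max principle gives the second bound.

A unit vector $v$ in the range of $P_t$ satisfies $(\zeta_1+\zeta_2)/2\ge\<v,H_tv\>\ge\zeta_2-C\|\Pi v\|$. This is the third bound.

Finally, $\|D_{t+1}-D_t\|_{L^2}\to0$ by \eqref{eq:descent}. Thus $Y=P_{t+1}^\perp P_t$ satisfies
\[H_{t+1}Y-YH_t=P_{t+1}^\perp(H_{t+1}-H_t)P_t\to0\,.\]
We have $H_{t+1}\succeq\zeta_2$ on the range of $P^\perp_{t+1}$, and $H_t\preceq(\zeta_1+\zeta_2)/2$ on the range of $P_t$. So this Sylvester equation gives $\|Y\|\to0$. In the same way $\|P_t^\perp P_{t+1}\|\to0$.
\end{proof}

\subsection{Part II: The plateau}

We prove Theorem \ref{thm:escape}(a). Apply Theorem \ref{thm:lift} with horizon $T_1=\lceil(\log n)^2\rceil$, so that $\eps_{T_1}=d^{-1/2+o(1)}$. Fix $\zeta<\zeta_*$. By \eqref{eq:dev} and Lemma \ref{lem:robust}(a),
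\[\|u^{t+1}\|\le(1-\eta\zeta)\|u^t\|+\eps_{T_1}\]
for $t\ge t_0$, as long as $\|u^t\|$ is below a fixed constant. Choosing $\zeta$ close to $\zeta_*$, we get by induction $\|u^t\|\le d^{-c}$ for all $t\le\min(T,T_1)$. Since $J$ is an isometry and $\|\theta^t\|\le C\sqrt{t+1}$, it follows that ${\rm Err}(\min(T,T_1))\to0$. Also $\|\btheta_\rH^\sT\btheta^t\|_F=\|\Pi u^t\|$. This settles the case $\zeta_*\le0$.

Now let $0<\zeta<\zeta_*$. We show that the iterates essentially stop moving after step $T_1$. By \eqref{eq:descent} and Lemma \ref{lem:robust}(a), the increments of $\theta^t$ eventually contract by a factor $1-\eta\zeta$ per step, so $\theta^t$ converges exponentially. Lemma \ref{lem:transfer}(b), applied to consecutive iterates, gives for $t_0\le t<T_1$
\[\|\btheta^{t+2}-\btheta^{t+1}\|\le(1-\eta\zeta/2)\|\btheta^{t+1}-\btheta^t\|+Cn^{-3}\,.\]
Hence $\|\btheta^{T_1+1}-\btheta^{T_1}\|\le n^{-2}$.

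Append to the run $T_1$ steps of the power method for the positive matrix $I-\eta\nabla^2\cL_n(\btheta^{T_1})$, started from an independent Gaussian input. With high probability the output is a unit vector whose Rayleigh quotient for $\nabla^2\cL_n(\btheta^{T_1})$ is within $o(1)$ of the minimum. By Lemmas \ref{lem:transfer}(c) and \ref{lem:robust}(a), $\nabla^2\cL_n(\btheta^{T_1})\succeq\zeta-o(1)$.

The Hessian of $\cL_n$ is $C\sqrt n$-Lipschitz. So $F_n$ contracts by a factor $1-\eta\zeta/2$ on the ball of radius $1/n$ about $\btheta^{T_1}$, and it maps this ball into itself. All later iterates stay in the ball, which completes the proof of (a).

\subsection{Part III: The direction of escape}

Assume the hypotheses of Theorem \ref{thm:escape}(b). Put $\alpha=1-\eta\zeta_1$ and $\beta=1-\eta\zeta_2$, so that $1<\beta<\alpha$. For $\gamma\in(0,1]$ define
\[G_t^\gamma(u):=\gamma\|P_tu\|-\|P_t^\perp u\|\,.\]

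\begin{lemma}\label{lem:cone}
For every $\gamma\in(0,1]$ and $\nu\in(\beta,\alpha)$ there are $\rho>0$ and $t_0$ with the following property. If $t\ge t_0$, $D\in\cN_t(\rho)$ and $\|u^+-(I-\eta H[D])u\|\le\rho\|u\|+\epsilon$, then $G_{t+1}^\gamma(u^+)\ge\nu G_t^\gamma(u)-2\epsilon$.
\end{lemma}

\begin{proof}
Let $a=\|P_tu\|$, $b=\|P_t^\perp u\|$ and $\sigma=\min\{\gamma(\alpha-\nu),\nu-\beta\}/2$. By Lemma \ref{lem:robust}(b), for small $\rho$ and large $t$,
\[\|P_{t+1}u^+\|\ge\alpha a-\sigma(a+b)-\epsilon\,,\qquad\|P_{t+1}^\perp u^+\|\le\beta b+\sigma(a+b)+\epsilon\,.\]
Hence $G^\gamma_{t+1}(u^+)\ge(\gamma\alpha-2\sigma)a-(\beta+2\sigma)b-2\epsilon\ge\nu(\gamma a-b)-2\epsilon$.
\end{proof}

Set $\nu_0=\sqrt{\alpha\beta}$ and $T=\lfloor(1+\eps)\tau_d(\zeta_1)\rfloor$. It suffices to treat small $\eps$, so we assume $\nu_0^{1+\eps}<\alpha$. Then $\nu_0^T\eps_T\to0$.

\begin{lemma}\label{lem:exit}
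There is $c_0>0$, independent of $\eps$, such that for every $\rho>0$ there is $L$ with the following property for large $d$. If $(u^t)$ satisfies \eqref{eq:dev} and $\|\Pi u^t\|<c_0$ for all $t\le T$, then $\|u^t\|\le\rho$ for all $t\le T-L$.
\end{lemma}

\begin{proof}
Let $\gamma=c_1/2$. By Lemma \ref{lem:cone}, there are $\rho_0,t_0$ such that
\begin{align}
G_{t+1}^{\gamma'}(u^{t+1})\ge\nu_0G_t^{\gamma'}(u^t)-2\eps_T\,,\qquad\gamma'\in\{\gamma/2,\gamma\}\,,\label{eq:coneu}
\end{align}
whenever $t\ge t_0$ and $\|u^t\|\le\rho_0$. Let $\tau$ be the first time at which $\|u^t\|>\rho_0$. For $t_0\le t\le\min(\tau,T)$, iterating \eqref{eq:coneu} gives $G_t^{\gamma/2}(u^t)\ge-C\nu_0^T\eps_T$. That is,
\begin{align}
\|P_t^\perp u^t\|\le\tfrac14c_1\|P_tu^t\|+o(1)\,.\label{eq:incone}
\end{align}
If $\tau\le T$, this implies $\|P_\tau u^\tau\|\ge\rho_0/2$ and
\[\|\Pi u^\tau\|\ge c_1\|P_\tau u^\tau\|-\|P^\perp_\tau u^\tau\|\ge c_1\rho_0/4=:c_0\,.\]
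Therefore $\tau>T$. If $\|u^t\|>\rho$ for some $t\le T-L$, then $t>t_0$, and \eqref{eq:incone} gives $G_t^\gamma(u^t)\ge\gamma\rho/5$. By \eqref{eq:coneu}, $\|u^{t+L}\|\ge\nu_0^L\gamma\rho/5-o(1)$. For large $L$ this contradicts $\tau>T$.
\end{proof}

\subsection{Part IV: Anti-concentration}

Let $\cB$ be the event $\{\Trec(c_0)>T\}$. We must show that $\prob(\cB)\to0$. Choose $\nu\in(\beta,\alpha)$ with $\nu^{1+\eps}>\alpha$, and take $\rho,t_0$ from Lemma \ref{lem:cone} with $\gamma=1$. Fix a unit vector $v$ in the range of $P_{t_0}$, and pull it back to time zero:
\[\psi:=(I-\eta H_0)^{-1}\cdots(I-\eta H_{t_0-1})^{-1}v\,.\]
We want to resample the initialization along a finite-dimensional version of $\psi$. The difficulty is that this direction itself depends on the initialization.

A \emph{program} is a finite sequence of operations, starting from $z$ and finitely many $e_j$. Each operation is a linear combination with fixed coefficients, a multiplication by $\sX$ or $\sX^*$, or a pointwise application of a Lipschitz function to elements of $L^2(\Omega)$. The next lemma is proved in Appendix \ref{app:program}.

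\begin{lemma}\label{lem:program}
Outputs of programs are dense in $K$. Suppose a fixed program is executed within a run of length $(\log d)^{O(1)}$, with $\bX,\bz$ in place of $\sX,z$ and with starting vectors of bounded norm. Then, with high probability, $J$ maps its output to within $o(1)$ of the output of the same program in $K$ on the images of the starting vectors.
\end{lemma}

Let $\epsilon_0=2^{-t_0}/10$. Choose a program $\Psi$ with $\|\Psi(\theta^0)-\psi\|\le\epsilon_0/3$. Here we display the dependence on the starting vectors $\theta^0$, which is Lipschitz. Choose $s\in(0,1)$ so that $2s\sqrt k\,{\rm Lip}(\Psi)\le\epsilon_0/3$. Let $\btheta^\sharp$ be an independent copy of $\btheta^0$, and put
\[\btheta'=\sqrt{1-s^2}\,\btheta^0+s\btheta^\sharp\,,\qquad\btheta''=s\btheta^0-\sqrt{1-s^2}\,\btheta^\sharp\,.\]
Then $\btheta'$ and $\btheta''$ are independent, and $\btheta^0=\sqrt{1-s^2}\,\btheta'+s\btheta''$.

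Let $\bpsi\in\reals^{d\times k}$ be the output of $\Psi$ in dimension $d$, with $\btheta'$ in place of $\theta^0$ and $\btheta_*$ in place of $\theta_*$. The remaining $e_j$ are replaced by deterministic orthonormal vectors orthogonal to $\btheta_*$, which are listed before $\btheta^\sharp$ among the inputs. By Lemma \ref{lem:program}, $\|J\bpsi-\psi\|\le\epsilon_0$ with high probability. In particular $\bpsi\ne0$; on the exceptional event $\bpsi=0$, replace it by a fixed unit vector.

Since $\btheta''$ is independent of $(\bX,\bz,\btheta')$, we can write
\[\btheta''=\btheta''_\perp+\frac{g}{\sqrt d}\,\frac{\bpsi}{\|\bpsi\|}\,,\]
with $g\sim\normal(0,1)$ independent of $\mathcal{A}:=\sigma(\bX,\bz,\btheta',\btheta''_\perp)$. Replace $g$ by an independent copy $\tilde g$. This gives an initialization $\tilde\btheta^0$, a trajectory $\tilde\btheta^t$ and an event $\tilde\cB$. The two trajectories are i.i.d.\ given $\mathcal{A}$, so
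\[\prob(\cB)^2\le\E\big[\prob(\cB|\mathcal{A})^2\big]=\prob(\cB\cap\tilde\cB)\,.\]
Moreover $\tilde\btheta^0-\btheta^0=\omega\bpsi$, where $(\log d)^{-1}\le\sqrt d\,|\omega|\le\log d$ with high probability.

Conditionally on $\tilde g$, consider the single run that computes $\bpsi$ and then both trajectories. With high probability both trajectories satisfy \eqref{eq:dev}, with the same $J$. By Lemma \ref{lem:transfer}(b), the difference $\Delta^t:=J(\tilde\btheta^t-\btheta^t)$ satisfies
\[\|\Delta^{t+1}-(I-\eta H[\tilde D_t])\Delta^t\|\le\eps_T\|\Delta^t\|+Cn^{-3}\,,\qquad\tilde D_t\in\cN_t\big(C\|u^t\|+C\|\Delta^t\|+\eps_T\big)\,.\]
For $t<t_0$, the matrices $\tilde D_t$ are bounded and converge to $D_t$ in $L^2$ as $d\to\infty$. So $H[\tilde D_t]\to H_t$ strongly. Since $\Delta^0/\omega=J\bpsi$ and $\|I-\eta H[D]\|\le2$, we obtain
\[\|\Delta^{t_0}/\omega-v\|\le2^{t_0}\epsilon_0+o(1)\le1/4\,,\qquad\text{hence}\qquad G_{t_0}^1(\Delta^{t_0})\ge|\omega|/2\,.\]

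On $\cB\cap\tilde\cB$, apply Lemma \ref{lem:exit} to both trajectories. It shows that $\|\Delta^t\|\le1$ and $\tilde D_t\in\cN_t(\rho)$ for all $t\le T-L$, with $L$ a constant. Lemma \ref{lem:cone} then yields
\[1\ge\|\Delta^{T-L}\|\ge\nu^{T-L-t_0}\big(|\omega|/2-Cn^{-3}\big)\,.\]
By the choice of $\nu$ we have $\nu^T\ge d^{1/2+c}$, so the right-hand side diverges. Hence $\prob(\cB\cap\tilde\cB)\to0$. This proves Theorem \ref{thm:escape}(b).

\begin{remark}\label{rmk:sphere}
For the uniform initialization on the sphere, normalize the columns of $\btheta^0$ and $\tilde\btheta^0$. This moves each of them by at most $\log d/\sqrt d$ with high probability. The components of $\psi$ are orthogonal to those of $\theta^0$, as noted at the end of Appendix \ref{app:schur}. So normalization changes $\Delta^0/\omega$ by at most $\epsilon_0+o(1)$, and the bound $\|\Delta^{t_0}/\omega-v\|\le1/4$ persists.
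\end{remark}

\subsection{Part V: The limit of the outlier equation}

We prove Theorem \ref{thm:threshold}. By Lemma \ref{lem:schur}(a), for each $\zeta<\mu$ the matrix $Q(\zeta)$ exists and $\sM_t(\zeta)\to\sM(\zeta)$. By \eqref{eq:schurmin}, $\sM$ is concave in $\zeta$, hence continuous. It is positive definite for $\zeta<-M_0$, and satisfies $\sM(\zeta)\succeq\sM(\zeta')+(\zeta'-\zeta)I$ for $\zeta<\zeta'$. Thus $\det\sM$ has at most $hk$ roots.

If $\zeta<\mu$ is not a root, then for large $t$ the number of eigenvalues of $H_t$ below $\zeta$ equals the number of negative eigenvalues of $\sM(\zeta)$. If there is no root, it follows that $\zeta_*=\mu$. Otherwise, let $\zeta_1$ be the smallest root, and take $\zeta_2\in(\zeta_1,\mu)$ with no root in $(\zeta_1,\zeta_2]$. Then $\Sigma_t$ is eventually non-empty and shrinks to $\{\zeta_1\}$, so $\zeta_*=\zeta_1$. When $\zeta_1<0$ we can take $\zeta_2<0$. Claims (a) and (b) now follow from Theorem \ref{thm:escape}.

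\appendix

\section{Auxiliary lemmas for the proof of Theorems \ref{thm:escape} and \ref{thm:threshold}}

We will repeatedly use the following identities, valid when $D+Q\succ0$. With $W:=(D+Q)^{-1}D$,
\begin{align}
\min_{b\in\reals^k}\big\{\<x+b,D(x+b)\>+\<b,Qb\>\big\}=\<x,\Phi(D,Q)x\>\,,\qquad\Phi(D,Q)=D(I-W)=QW\,,\label{eq:square}
\end{align}
and the minimum is attained at $b=-Wx$.

\subsection{Proof of Lemma \ref{lem:schur}}\label{app:schur}

\paragraph{An invariant subspace.} Let $K'_0$ be the span of $\theta^0$ and $\theta_\rE$, and let $K'_{j+1}=K'_0\oplus BL^2(\sigma(y,AK_j'))$. Let $K'$ be the closure of the union of these increasing spaces. Put $\cG=\sigma(y,AK')$ and $N=(K'\oplus\Theta_\rH)^\perp$. Then $K'=K_0'\oplus BL^2(\cG)$.

For $u\in N$, the variable $Au$ is independent of $(\cG,\xi)$. For $u\in\Theta_\rH$, condition \eqref{eq:hard} gives $\E[Au|\cG]=0$. Hence $\sX K'\subset L^2(\cG)$ and $\sX^*L^2(\cG)\subset K'$. By induction $\theta^t\in K'^k$. So $\Pi\theta^t=0$, and $r^t,D_t$ are $\cG$-measurable. For bounded $\cG$-measurable $f$, the same facts give
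\begin{align}
A^*(fAu)=\E[f]\,u\ \ (u\in N)\,,\qquad A^*(fAu)\in\Theta_\rH\ \ (u\in\Theta_\rH)\,,\qquad B(fAu)\in N\ \ (u\in N\oplus\Theta_\rH)\,.\label{eq:rules}
\end{align}

\paragraph{A control problem.} Let $D^{(1)},D^{(2)},\dots$ be i.i.d.\ copies of $D$. A \emph{path} is a sequence $x=(x_j)_{j\ge0}$ such that $x_j\in\reals^k$ is a function of $D^{(1)},\dots,D^{(j)}$ and $\sum_j\E|x_j|^2<\infty$. Its cost is
\[\cJ(x):=\sum_{j\ge0}\E\Big[\big\<x_j+\delta^{-1/2}x_{j+1},D^{(j+1)}(x_j+\delta^{-1/2}x_{j+1})\big\>+(\lambda-\zeta)|x_j|^2\Big]\,.\]
Fix a unit vector $e\in K_0\cap N$. Define linear maps $I_j$ on functions of $D^{(1)},\dots,D^{(j)}$ by
\[I_01=e\,,\qquad I_{j+1}\big(f\cdot\chi(D^{(j+1)})\big)=B\big(\chi(D)\,AI_jf\big)\,,\]
where $f$ is a function of the first $j$ copies. By \eqref{eq:rules} and independence, these extend to isometries into $N$ with mutually orthogonal ranges. For $v=\sum_jI_jx_j$ we have $\sX v=\sum_jB^*I_{j+1}(x_j+\delta^{-1/2}x_{j+1})$. Multiplying the $j$-th term by $D$ amounts to multiplying its argument by $D^{(j+1)}$. Therefore
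\begin{align}
\cJ(x)=\<v,(H[D]-\zeta)v\>\ge\kappa\sum_j\E|x_j|^2\,.\label{eq:coercive}
\end{align}

\paragraph{Proof of (a).} By \eqref{eq:coercive}, $\cJ$ has a unique minimizer among paths with a given $x_0$. The minimizer is linear in $x_0$. Write the minimum as $\<x_0,Qx_0\>/\delta$. Then $\kappa\preceq Q/\delta\preceq\E D+\lambda-\zeta$. Conditionally on $D^{(1)}$, the sequence $(x_1,x_2,\dots)$ is again a path. Optimizing over $x_2,x_3,\dots$ and writing $x_1=\sqrt\delta\,b(D^{(1)})$, we get
\[\delta^{-1}\<x_0,Qx_0\>=(\lambda-\zeta)|x_0|^2+\min_{b}\E\big[\<x_0+b,D(x_0+b)\>+\<b,Qb\>\big]\,.\]
For $x_0=0$, the bound \eqref{eq:coercive} gives $\E\<b,(D+Q)b\>\ge\kappa\delta\,\E|b|^2$ for all $b$. Hence $D+Q\succeq\kappa\delta$ almost surely. By \eqref{eq:square}, $Q$ solves \eqref{eq:MDE}, and the optimal path is $x_{j+1}=-\sqrt\delta\,W^{(j+1)}x_j$, where $W^{(j)}=(D^{(j)}+Q)^{-1}D^{(j)}$. Define $\cW(\Gamma):=\delta\,\E[W\Gamma W^\sT]$. Applying \eqref{eq:coercive} to the optimal paths gives
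\begin{align}
\sum_{j\ge0}{\rm Tr}\,\cW^j(I_k)\le C\,.\label{eq:stable}
\end{align}

Any solution $Q$ that satisfies \eqref{eq:stable} is the largest one. Indeed, let $Q'$ be any solution. Summing \eqref{eq:square} over $j$ shows that $\cJ(x)\ge\<x_0,Q'x_0\>/\delta$ for every path. The recursion $x_{j+1}=-\sqrt\delta\,W^{(j+1)}x_j$ defines a path by \eqref{eq:stable}, and its cost is exactly $\<x_0,Qx_0\>/\delta$. So $Q\succeq Q'$.

Finally, equation \eqref{eq:MDE}, the bounds on $Q$ and $D+Q$, and \eqref{eq:stable} pass to subsequential limits when $D$ converges in law. This proves the continuity claim.

\paragraph{Proof of (b).} Define $\cT v:=-\sqrt\delta\,B(WAv)$. By \eqref{eq:rules}, $\cT$ maps $(N\oplus\Theta_\rH)^k$ into $N^k$. If $u\in N^k$ has Gram matrix $\Gamma$, then $\cT u$ has Gram matrix $\cW(\Gamma)$. By \eqref{eq:stable}, $\cW$ has spectral radius less than one.

Let $c$ be a $k$-tuple in $\Theta_\rH\oplus\reals e$. Then the series $v=\sum_{j\ge0}\cT^jc$ converges, and $v-c=\cT v\in N^k$. Since $B^*c=0$,
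\begin{align}
\sX v=(I-W)Av\,,\qquad D\sX v=\Phi Av=QWAv\,,\label{eq:deloc}
\end{align}
with $\Phi=\Phi(D,Q)$. By \eqref{eq:rules}, $A^*(\Phi Av)=A^*(\Phi Ac)+\E[\Phi](v-c)$. Also $\delta^{-1/2}B(\Phi Av)=-\delta^{-1}Q(v-c)$. Using \eqref{eq:MDE}, we find
\begin{align}
(H[D]-\zeta)v=A^*(\Phi Ac)+(\lambda-\zeta)c\,.\label{eq:resolvent}
\end{align}
For $c\in\Theta_\rH^k$, the right-hand side is $\sM(\zeta)c$. Projecting \eqref{eq:resolvent} onto $\ker\Pi$ and using $H^\perp[D]\succeq\zeta+\kappa$, we get $\|v-c\|\le M_0\|c\|/\kappa$. The $L^4$ bound follows from \eqref{eq:deloc}, because $W$ is bounded and $Av$ is Gaussian. This proves the lemma.

For Remark \ref{rmk:sphere}, note that $v(c)\perp K'^k$. Each $H_t$ is self-adjoint and preserves $K'^k$, so it preserves the orthogonal complement as well. Hence $\psi\perp K'^k$.

\subsection{Proof of Lemma \ref{lem:program}}\label{app:program}

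Let $K^\circ\subset K$ and $L^\circ\subset L^2(\Omega)$ be the closures of the sets of outputs. These are linear spaces, closed under the allowed operations. We show by induction that $K_{\le j}:=K_0\oplus\dots\oplus K_j\subset K^\circ$ and $B^*K_{\le j}\subset L^\circ$. This is clear for $j=0$.

If it holds for $j$, then $Av=\sX v-\delta^{-1/2}B^*v\in L^\circ$ for $v\in K_{\le j}$. Lipschitz functions of $z$ and finitely many such $Av$ are dense in $L^2(\cF_j)$. So $B^*K_{\le j+1}=L^2(\cF_j)\subset L^\circ$. For $f\in L^2(\cF_j)$ we have $A^*f\in K_{\le j}$, whence $Bf=\sqrt\delta\,(\sX^*f-A^*f)\in K^\circ$. Thus $K_{\le j+1}\subset K^\circ$.

The second claim follows from \eqref{eq:L0}--\eqref{eq:L2}, by induction on the number of operations.

\subsection{Proof of Proposition \ref{prop:meaning}}\label{app:meaning}

(a) The lower bound on $\lmin(\nabla^2\cL_n(\btheta^t))$ follows from the power method and Lemmas \ref{lem:transfer}(c) and \ref{lem:robust}(a), as in Section \ref{sec:escape}, Part II. For the upper bound, recall from Part V of that section that $\lmin(H_t)\to\zeta_*$. By Lemma \ref{lem:program}, some program outputs a unit vector $v$ with $\<v,H_tv\>\le\zeta_*+\eps/2$. Execute it in dimension $d$ and apply Lemma \ref{lem:transfer}(c). The claim follows because $H[D]\to H_t$ strongly when $D\to D_t$ in $L^2$.

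(b) Let $Q$ be as in the definition of ${\sf e}$. For $v\in K^k$, the variable $b=\delta^{-1/2}B^*v$ satisfies $\E\<b,Qb\>\le\<v,Qv\>/\delta$. So \eqref{eq:square} gives, for every $\cD$-valued $D$,
\begin{align}
\<v,H[D]v\>\ge\E\<Av,\Phi(D,Q)Av\>+\<v,(\lambda-Q/\delta)v\>\,.\label{eq:SOS}
\end{align}
The upper bound on $\mu$ holds because $D_\infty\in\cN_t(\rho)$ for large $t$. For the lower bound, choose $\cD$-valued $D^j\to D_\infty$ in $L^2$ and unit vectors $v_j\in\ker\Pi$ with $\<v_j,H[D^j]v_j\>\to\mu$. We may assume that $v_j$ converges weakly to some $v$. Put $u_j=v_j-v$. Since $H[D^j]\to H[D_\infty]$ strongly,
\[\<v_j,H[D^j]v_j\>=\<v,H[D_\infty]v\>+\<u_j,H[D^j]u_j\>+o(1)\,.\]
The centered products of components of $Au_j$ lie in the second Wiener chaos and tend weakly to zero in $L^2$. Also $\Phi(D^j,Q)\to\Phi(D_\infty,Q)$ in $L^2$. Hence \eqref{eq:SOS} gives $\liminf_j\<u_j,H[D^j]u_j\>\ge{\sf e}\,(1-\|v\|^2)$, which proves the claim.

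\section{Proofs for the applications}\label{app:applications}

\subsection{The response function}

Define deterministic $k\times k$ matrices $R(t,s)$ and bounded $\cG$-measurable matrices $\Lambda(t,s)$, for $s\le t$, by $R(s,s)=I_k$ and
\begin{align*}
R(t+1,s)&=(1-\eta\lambda)R(t,s)-\eta\sum_{j=s}^t\E[\Lambda(t,j)]R(j,s)\,,\\
\Lambda(t,s)&=D_t\Big({\bf1}_{s=t}I_k-\frac\eta\delta\sum_{j=s}^{t-1}R(t,j+1)\Lambda(j,s)\Big)\,.
\end{align*}

\begin{lemma}\label{lem:response}
Let $w^t=A\theta^t$. For suitable matrices $m_t$,
\begin{align}
\theta^t=R(t,0)\theta^0+m_t\theta_\rE-\frac\eta{\sqrt\delta}\sum_{s<t}R(t,s+1)B\ell^s\,,\qquad r^t=w^t-\frac\eta\delta\sum_{s<t}R(t,s+1)\ell^s\,.\label{eq:usual}
\end{align}
Let $e\in K_0\cap N$ be a unit vector and $c\in\reals^k$. Put $v^s=ce$, and $v^{t+1}=(I-\eta H_t)v^t$ for $t\ge s$. Then $v^t\in N^k$, and its coefficient along $e$ is $R(t,s)c$.
\end{lemma}

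The process $(w^t)$ is Gaussian with covariance $C_\theta$, and the vectors $\delta^{-1/2}B\ell^t$ have Gram matrices $\E[\ell^t\ell^{s\sT}]/\delta$. Thus \eqref{eq:usual} is the discrete-time DMFT system of \cite{CCM21}.

\begin{proof}
The first identity at time $t$ implies the second. Hence, for fixed $\xi$, the variable $\ell^t$ is a Lipschitz function of $w^0,\dots,w^t$, with partial derivatives $\Lambda(t,s)$. Gaussian integration by parts gives $A^*\ell^t=\sum_{s\le t}\E[\Lambda(t,s)]\theta^s$ modulo the span of $\theta_*$. There is no component along $\theta_\rH$, since both sides lie in $K'^k$. Insert this in \eqref{eq:DMFT} and solve the resulting linear recursion. This gives the first identity at time $t+1$.

Similarly, put $f^t=D_t\sX v^t$, and suppose that
\[v^j=R(j,s)ce-\frac\eta{\sqrt\delta}\sum_{i=s}^{j-1}R(j,i+1)Bf^i\in N^k\qquad\text{for }s\le j\le t\,.\]
The recursion for $\Lambda$ then gives $f^t=\sum_{j=s}^t\Lambda(t,j)Av^j$. By \eqref{eq:rules}, $A^*f^t=\sum_j\E[\Lambda(t,j)]v^j$ and $Bf^t\in N^k$. So the same formula holds at time $t+1$.
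\end{proof}

\subsection{Proof of Theorem \ref{thm:fixed}}

The increments $\theta^{t+1}-\theta^t$ lie in $\ker\Pi$ and tend to zero by \eqref{eq:descent}. For large $t$, each increment is therefore the image of the preceding one under $I-\eta H^\perp[D]$, for some $D\in\cN_t(\rho)$. So the increments contract by a factor $1-\eta\mu/2$, and $\theta^t$ converges exponentially. The matrix $D_\infty=D(\theta^\infty)$ is $\cG$-measurable, and $H^\perp[D_\infty]\succeq\mu$.

In the same way, Lemma \ref{lem:response} gives $|R(t,s)|\le C(1-\eta\mu/2)^{t-s}$. Since $H_t\to H[D_\infty]$ strongly, $\eta\sum_{s<t}R(t,s+1)c$ converges to the coefficient along $e$ of $H^\perp[D_\infty]^{-1}(ce)$. Apply \eqref{eq:resolvent} with $\zeta=0$ and with $ce$ in place of $c$. Its right-hand side equals $\delta^{-1}(Qc)e$, so this coefficient is $\delta Sc$. Passing to the limit in \eqref{eq:usual}, we get
\[\theta^\infty=m\theta_\rE-\sqrt\delta\,SB\ell^\infty\,,\qquad r^\infty=w^\infty-S\ell^\infty\,,\qquad w^\infty=A\theta^\infty\,.\]
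This gives the law of $w^\infty$. The equation for $S$ is \eqref{eq:MDE} at $\zeta=0$. The equation for $m$ is the projection of $\nabla\cL(\theta^\infty)=0$ on $\theta_\rE$.

It remains to check strong convexity. Fix $D^\circ\in\cD$. Let $D^j$ equal $D^\circ$ on a $\cG$-measurable event of probability $1/j$, and $D_\infty$ elsewhere. For large $j$ we have $H^\perp[D^j]\succeq\mu/2$. Apply Lemma \ref{lem:schur}(a) and let $j\to\infty$. This gives $D^\circ+S^{-1}\succeq\mu\delta/2$. So the minimization in the theorem is strongly convex, and $r^\infty=w^\infty-S\ell^\infty$ is its stationarity condition.

\subsection{Proof of Corollary \ref{cor:sharp}}

Apply \eqref{eq:SOS} with $Q=qI_k$ to a unit vector $v\in\ker\Pi$ and $D\in\cN_t(\rho)$. The map $\Phi(\cdot,Q)$ is Lipschitz on $\cD$ and $Av$ is Gaussian, so replacing $D$ by $D_t$ costs $O(\rho)$. Moreover, $\Phi(D_t,Q)\succeq qd_-(y)/(q+d_-(y))$, and $Av$ is independent of $y$. This proves the lower bound on $\mu$. Theorems \ref{thm:fixed} and \ref{thm:threshold} now apply, and $\zeta_*$ has the sign of $\lmin(\sM(0))$. The conclusions follow from Theorems \ref{thm:escape}(a) and \ref{thm:threshold}(a).

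In Example \ref{ex:both}, $\mu$ stays bounded away from zero as $\delta\to\infty$, so $S\le C/\delta$ by Lemma \ref{lem:schur}(a). Also $\|\ell^\infty\|\le C$, because $\lambda\|\theta^\infty\|^2\le2\cL(\theta^0)$. Hence $\|r^\infty\|\le C/\sqrt\delta$, and $\sM(0)\to\lambda-\lambda_0$.

\subsection{Proof of Corollary \ref{cor:large}}

We have $\|\sX-A\|=\delta^{-1/2}$. For $\theta\perp\theta_*$ with $\|\theta\|=s$, integration by parts gives $A^*\ell(A\theta;\xi)=\E[\Ls''(sG;y)]\theta$ and $V'(s)=s(\lambda+\E\Ls''(sG;y))$. Therefore
\[\|\theta^{t+1}\|=\|\theta^t\|-\eta V'(\|\theta^t\|)+O\big(\delta^{-1/2}(1+\|\theta^t\|)\big)\,.\]
The fixed point $s_\infty$ is attracting, since $0<\eta V''(s_\infty)<1$. So for large $\delta$ we have $\limsup_t|\|\theta^t\|-s_\infty|=O(\delta^{-1/2})$.

Write $\theta^t=\|\theta^t\|\hat\theta^t$, with $\hat\theta^t\perp\theta_*$ a unit vector. For large $t$ and $D\in\cN_t(\rho)$, the operator $H[D]$ is within $O(\delta^{-1/2}+\rho)$ in norm of
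\[v\mapsto A^*\big(\Ls''(s_\infty A\hat\theta^t;y)Av\big)+\lambda v\,.\]
By \eqref{eq:hard}, this operator has eigenvalue $\zeta_\infty$ on $\theta_*$ and eigenvalue $V''(s_\infty)>0$ on $\hat\theta^t$. On their orthogonal complement it equals $\lambda+\E\Ls''(s_\infty G;y)$. This number is $0$ if $s_\infty\ne0$, and $V''(0)>0$ otherwise.

Thus $\mu\ge-C\delta^{-1/2}$. For large $t$, the spectrum of $H_t$ below $\zeta_\infty/2$ consists of one eigenvalue, which is within $C\delta^{-1/2}$ of $\zeta_\infty$. The claim follows from the two parts of Theorem \ref{thm:escape}.

\end{document}
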